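\documentclass[leqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Rn}{\mathbb{R}^n}
\newcommand{\Hil}{\mathcal{H}}
\newcommand{\Pol}{\mathcal{P}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\ksh}{k^\sharp}
\newcommand{\da}{\partial^\alpha}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\dir}{dir}

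\begin{document}

\title{Quadratic Selection and Sums of Squares of $C^m$ Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Which functions on $\Rn$ are sums of squares of $C^m$ functions? We answer this question for all $m$ and $n$. More generally, given closed convex sets $K(x)$ of symmetric matrices, we decide whether some $C^m$ matrix function $F$ satisfies $F(x)F(x)^*\in K(x)$ at every point of a closed set.

The jets of the solutions do not form convex sets, but their Gram matrices do. Building on the work of Jiang, Luli and O'Neill on convex bundles, we define a Glaeser refinement of Gram matrices and show that it stabilizes after an explicit number of steps. The stable fibers consist exactly of the Gram matrices of jets of solutions, and they determine the least $C^m$ norm of a solution up to a constant. For semialgebraic data the criterion is a decision procedure.
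\end{abstract}

\maketitle

\section{Introduction}

Fix integers $m\ge0$ and $n,d\ge1$, and let $\Hil=\ell^2$. We write $C^m(\Rn,\Hil^d)$ for the space of $m$ times continuously differentiable maps $F=(F_1,\dots,F_d)$ with $F_i:\Rn\to\Hil$. Such maps need not be bounded. We put
\[
\|F\|_{C^m}=\sup_x\Big(\sum_{|\alpha|\le m}|\da F(x)|^2\Big)^{1/2}.
\]
We regard $F(x)$ as a matrix with $d$ rows, so that $F(x)F(x)^*$ has entries $\langle F_i(x),F_j(x)\rangle$. The map $F$ has \underline{width} at most $N$ if all the $F_i$ take values in one subspace of dimension at most $N$. Up to an isometry, $F$ is then a $d\times N$ matrix of real functions. Constants $C$ depend only on $m,n,d$.

\begin{problem}[Sums of squares]\label{prob:sos}
Let $E\subset\Rn$ be closed and $f:E\to[0,\infty)$. How can one decide whether $f$ agrees on $E$ with a finite sum of squares of $C^m$ functions?
\end{problem}

This is a differentiable counterpart of Hilbert's question on nonnegative polynomials, and $E=\Rn$ is already the main case. Fefferman and Phong \cite{FP} showed that nonnegative $C^{3,1}$ functions are sums of squares of $C^{1,1}$ functions. Bony \cite{Bony} showed that a nonnegative $C^{2m}$ function of one variable is a sum of two squares of $C^m$ functions. On the other hand, Bony, Broglia, Colombini and Pernazza \cite{BBCP} found nonnegative $C^\infty$ functions on $\R^4$, and flat ones on $\R^5$, which are not sums of squares of $C^2$ functions. Sufficient conditions appear in \cite{Bony,KS1,Mac,MBR}. We know of no earlier necessary and sufficient condition for $m,n\ge2$; MacDonald \cite{Mac} points out the lack of one in the H\"older classes.

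\begin{problem}[Factorization]\label{prob:matrix}
Let $a(x)$, $x\in E$, be positive semidefinite $d\times d$ matrices. How can one decide whether $a=FF^*$ on $E$ for a $C^m$ map $F$ of finite width?
\end{problem}

For $d=n$, this asks when $\sum a_{ij}\partial_i\partial_j$ is the principal part of a sum of squares of $C^m$ vector fields. Korobenko and Sawyer pose the problem for $C^{2,\delta}$ fields in \cite[Problem 1]{KS1}, and give sufficient conditions in \cite{KS2}. Both problems are special cases of the next one.

\begin{problem}[Quadratic selection]\label{prob:quad}
For each $x\in E$, let $K(x)$ be a closed convex set of symmetric $d\times d$ matrices. How can one decide whether there is a $C^m$ map $F$ of finite width with $F(x)F(x)^*\in K(x)$ for all $x\in E$?
\end{problem}

A $C^m$ map into $\Hil^d$ satisfying this constraint at the points of $S\subset E$ is called a \underline{solution on $S$}. Bounds for solutions on finite sets cannot decide these problems. Indeed, the examples of \cite{BBCP} are sums of squares of $C^{1,1}$ functions. On finite subsets of a ball they therefore have $C^2$ solutions of uniformly bounded norm.

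To state our answer we need some definitions. Let $\Pol$ be the space of $\R^d$-valued polynomials of degree at most $m$, with inner product $\sum_\alpha\da p(0)\cdot\da q(0)/\alpha!$. Put
\[
D=\dim\Pol,\qquad L=D(D+1)/2,\qquad \ksh=2^{L+1}.
\]
A \underline{jet} is an $\Hil^d$-valued polynomial $P$ of degree at most $m$, such as the Taylor polynomial $J_xF$. We identify $P$ with the operator $\Hil\to\Pol$, $e\mapsto P(\cdot)e$, and write $|P|$ for its Hilbert--Schmidt norm. Its \underline{Gram matrix} is $\gamma(P)=PP^*$. It lies in the $L$-dimensional space of symmetric operators on $\Pol$. Two jets have the same Gram matrix exactly when they differ by an orthogonal map of $\Hil$.

A \underline{convex bundle} over $E$ is a family $H=(H(x))_{x\in E}$ of convex, possibly empty, sets of Gram matrices. Since $P(x)P(x)^*$ depends linearly on $\gamma(P)$, Problem \ref{prob:quad} gives the convex bundle
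\[
H_0(x)=\{\gamma(P):P(x)P(x)^*\in K(x)\}.
\]

\begin{definition}\label{def:GR}
Let $\GG_H(x_0)$ be the set of Gram matrices $g$ with the following property. For every $\eps>0$ there is $\delta>0$ such that, whenever $S\subset E\cap B(x_0,\delta)\setminus\{x_0\}$ and $\#S\le\ksh$, there are jets $P_x$, $x\in S\cup\{x_0\}$, with $\gamma(P_{x_0})=g$, with $\gamma(P_x)\in H(x)$ for $x\in S$, and with
\begin{equation}\label{eq:GR}
|\da(P_x-P_{x'})(x)|\le\eps|x-x'|^{m-|\alpha|}\quad\text{for }|\alpha|\le m,\ x\ne x'.
\end{equation}
The \underline{Glaeser refinement} of $H$ has fibers $H(x)\cap\GG_H(x)$. The bundle $H$ is \underline{stable} if it equals its refinement. We write $H_{l+1}$ for the refinement of $H_l$.
\end{definition}

The jets in this definition may be taken of joint width at most $(\ksh+1)D$. The conditions on them are convex conditions on their joint Gram matrix.

Refinements of affine bundles go back to Glaeser \cite{G} and to Bierstone, Milman and Paw{\l}ucki \cite{BMP}. Fefferman \cite{F06} used them to solve Whitney's extension problem. Our starting point is the discovery of Jiang, Luli and O'Neill \cite{JLO} that convex fibers are enough. Near a relative interior point a convex set looks like an affine space, and so the dimension count that ends the refinement survives. They combine this with the finiteness principle of Fefferman, Israel and Luli \cite{FIL} to decide when convex sets in $\R^d$ have a $C^m$ selection. Three difficulties arise in carrying their scheme over to Problem \ref{prob:quad}.
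\begin{enumerate}
\item Convexity holds for Gram matrices, while Taylor's theorem concerns jets. The refinement has to link the two.
\item The finiteness principle of \cite{FIL} does not apply, since a Gram matrix determines its jet only up to rotation. The rotations must be chosen coherently at all points and scales.
\item The finiteness principle needs one modulus of continuity for all small configurations of points, although our fibers need be neither closed nor continuous.
\end{enumerate}

\begin{theorem}[Qualitative Main Theorem]\label{thm:qual}
There is $N=N(m,n,d)$ such that the following holds for every closed $E\subset\Rn$ and all closed convex sets $K(x)$.
\begin{enumerate}
\item The bundle $H^*:=H_{2L+3}$ is stable.
\item There is a solution on $E$ if and only if every fiber of $H^*$ is nonempty. In that case there is one of width at most $N$.
\item In that case, for each $x_0\in E$,
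\[
H^*(x_0)=\{\gamma(J_{x_0}F):F\text{ is a solution on $E$ of width at most }N\}.
\]
\end{enumerate}
\end{theorem}

For a bundle $H$ with nonempty fibers, put
\[
\|H\|=\sup_{\substack{S\subset E\\ \#S\le\ksh}}\inf\{\|F\|_{C^m}:F\text{ has compact support, }\gamma(J_xF)\in H(x)\text{ for }x\in S\}.
\]

\begin{theorem}[Quantitative Main Theorem]\label{thm:quant}
Suppose that $E$ is compact and that every fiber of $H^*$ is nonempty. Then $\|H^*\|<\infty$, and every solution on $E$ has $C^m$ norm at least $\|H^*\|$. For each $M>\|H^*\|$ there is a solution on $E$ of width at most $N$ and $C^m$ norm at most $CM$.
\end{theorem}

The criterion is explicit. The constants $N$ and $C$ come from a compactness argument, and we do not estimate them.

Section \ref{sec:app} gives applications, and Section \ref{sec:term} proves that the refinement terminates. After some preliminaries in Section \ref{sec:prelim}, we deal with the second difficulty in Section \ref{sec:fin} and with the third in Section \ref{sec:mod}. The main theorems are proved in Section \ref{sec:main}. Section \ref{sec:k} contains the argument that makes $\ksh$ explicit. From the extension literature we use only Whitney's classical theorem \cite{W}; the other results cited above supply ideas, which we credit where they occur.

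\section{Applications}\label{sec:app}

\subsection{Solution to Problems \ref{prob:sos} and \ref{prob:matrix}}
Take $K(x)=\{f(x)\}$ with $d=1$, or $K(x)=\{a(x)\}$. In the first case $H_0(x)$ consists of the Gram matrices of those sums of squares of polynomials of degree at most $m$ which take the value $f(x)$ at $x$.

\begin{corollary}
The function $f$ is a sum of squares of $C^m$ functions on $E$ if and only if $H_{2L+3}$ has no empty fiber. The same criterion decides whether $a$ has a $C^m$ factorization.
\end{corollary}

The algebraic obstruction of \cite{BBCP} appears at the first step. Let $f$ be a form of degree $2m$ on $\Rn$, and let $\gamma(P)\in H_1(0)$. Then $|P(x)|=\sqrt{f(x)}+o(|x|^m)$. This forces $P$ to be homogeneous of degree $m$, and $f(x)=|P(x)|^2$.

\subsection{Other constraints}
Write $b=(b_{ij})$ for a symmetric matrix.

A certificate $f=\sum_{j=1}^d\phi_js_j$, with given functions $\phi_j$ and unknown sums of squares $s_j$ of $C^m$ functions, corresponds to $K(x)=\{b:\sum\phi_j(x)b_{jj}=f(x)\}$.

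Let $I_1,I_2$ be the ideals of $C^m$ functions vanishing on closed sets $E_1,E_2$. Membership of $f$ in the product $I_1I_2$ corresponds to $d=2$, with $b_{12}=f(x)$ everywhere and $b_{jj}=0$ for $x\in E_j$.

The selection problem of \cite{JLO} for closed convex sets $\mathcal K(x)\subset\R^{d-1}$ corresponds to $b_{11}=1$ and $(b_{12},\dots,b_{1d})\in\mathcal K(x)$. A selection $u$ gives the solution $(1,u)$, and a solution $F$ gives the selection $(\langle F_1,F_j\rangle)_{j\ge2}$.

\subsection{Semialgebraic data}

\begin{corollary}
If $E$ and $K$ vary in a semialgebraic family, the parameters for which Problem \ref{prob:quad} is solvable form a semialgebraic set, which can be computed from the family. In particular, among the polynomials of a given degree, the sums of squares of $C^m$ functions form a semialgebraic cone.
\end{corollary}

\begin{proof}
One refinement is a first-order formula in the graph of the bundle. Compose $2L+3$ such formulas and apply the Tarski--Seidenberg theorem.
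\end{proof}

\section{Termination Lemma}\label{sec:term}

We identify $\Hil\oplus\Hil$ with $\Hil$. The \underline{mixture} of two maps or jets $F^0,F^1$ is $\sqrt{1-t}\,F^0\oplus\sqrt t\,F^1$, where $0\le t\le1$. Its Gram matrices are the corresponding convex combinations. Its squared norms and seminorms are at most the corresponding convex combinations. Mixing the jets in Definition \ref{def:GR} shows that $\GG_H(x)$ is convex, so every $H_l$ is a convex bundle.

\begin{lemma}[Termination]\label{lem:term}
For any convex bundle $H_0$, the bundle $H_{2L+3}$ is stable.
\end{lemma}

The proof adapts the local dimension argument of \cite{JLO}. It uses the following two properties of the refinement.

\begin{lemma}\label{lem:local}
\begin{enumerate}
\item If $g\in\GG_H(x_0)$, then $\dist(g,H(x))\to0$ as $x\to x_0$ in $E\setminus\{x_0\}$.
\item Let $O\subset E$ be relatively open, and let $\NN$ be an open set of symmetric operators. If $\overline{H(x)}\cap\NN=\overline{H'(x)}\cap\NN$ for all $x\in O$, then $\GG_H(x)\cap\NN=\GG_{H'}(x)\cap\NN$ for all $x\in O$.
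\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:GR}, $P_x$ is close to $P_{x_0}$ when $\eps$ is small. This gives (1).

For (2), let $g\in\GG_H(x_0)\cap\NN$. For small $\eps$ and $\delta$, the matrices $\gamma(P_x)$, $x\in S$, lie in $\NN$, and hence in $\overline{H'(x)}$. Write $P_x=\gamma(P_x)^{1/2}I_x$, where $I_xI_x^*$ is the identity. Replacing $\gamma(P_x)$ in this formula by a nearby element of $H'(x)$ changes $P_x$ as little as we please. Thus \eqref{eq:GR} holds for $H'$ with $2\eps$.
\end{proof}

\begin{lemma}\label{lem:dim}
Let $0\le j\le L$. If $\dim H_{2j+2}(x)\ge L-j$, then the relative interior of $H_{2j+2}(x)$ lies in every $H_l(x)$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:term} via Lemma \ref{lem:dim}]
Taking $j=L$, we see that $H_{2L+2}(x)$ and $H_{2L+3}(x)$ have the same closure for every $x$. By Lemma \ref{lem:local}(2), the two bundles have the same sets $\GG(x)$. Hence $H_{2L+4}=H_{2L+3}$.
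\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:dim}]
We use induction on $j$. Put $e=\dim H_{2j+2}(x)$, and let $g$ be a relative interior point. Choose an $e$-simplex in $H_{2j+2}(x)$ with $g$ in its relative interior.

By Lemma \ref{lem:local}(1), for $y$ in a neighborhood $O$ of $x$ the fiber $H_{2j+1}(y)$ contains an $e$-simplex $\Sigma_y$ close to this one. Barycentric coordinates vary continuously. So, after shrinking $O$, there is an open ball $\NN\ni g$ such that $\operatorname{aff}(\Sigma_y)\cap\NN\subset\Sigma_y$ for all $y\in O$.

If $\dim H_{2j}(y)>e$, then $j\ge1$ and the induction hypothesis applies at $y$. In this case $H_{2j}(y)$ and $H_{2j+1}(y)$ have the same closure. Otherwise $H_{2j}(y)\subset\operatorname{aff}(\Sigma_y)$, and both fibers meet $\NN$ in $\Sigma_y\cap\NN$. In either case their closures agree in $\NN$.

By Lemma \ref{lem:local}(2), $H_{2j+2}(y)\cap\NN=H_{2j+1}(y)\cap\NN$ for $y\in O$. Repeating this step, we find that $H_l(y)\cap\NN$ does not depend on $l\ge2j+1$. So $g\in H_l(x)$ for all $l$.
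\end{proof}

\section{Preliminaries}\label{sec:prelim}

A \underline{modulus} is a nondecreasing function $\omega:[0,\infty)\to[0,\infty)$ such that $\omega(0+)=0$, $\omega(1)=1$, and $\omega(t)/t$ is nonincreasing. Put
\[
[F]_\Omega=\sup_{x\ne x'\in\Omega}\frac{|\nabla^mF(x)-\nabla^mF(x')|}{\omega(|x-x'|)},\qquad
\|F\|_{C^{m,\omega}}=\max\{\|F\|_{C^m},[F]_{\Rn}\},
\]
\[
\tau_{y,\delta}F(x)=\frac{F(y+\delta x)}{\delta^m\omega(\delta)},\qquad |P|_{y,\delta}=|\tau_{y,\delta}P|.
\]
For $|y-y'|\le\delta\le\delta'$ we have
\begin{equation}\label{eq:scales}
|P|_{y,\delta'}\le|P|_{y,\delta}\le(\delta'/\delta)^{m+1}|P|_{y,\delta'},\qquad |P|_{y',\delta}\le C|P|_{y,\delta}.
\end{equation}
Taylor's theorem gives $|J_yF-J_{y'}F|_{y,\delta}\le C[F]_\Omega$ when $y,y'$ also lie in a convex set $\Omega$. We use these estimates without further comment.

\begin{lemma}[Whitney's theorem for finite sets \cite{W,St}]\label{lem:W}
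Let $S$ be finite, and let $P_x$, $x\in S$, be jets with $|\da P_x(x)|\le M$ for $|\alpha|\le m$. If \eqref{eq:GR} holds with $\eps=M$, there is a compactly supported $F$ with $J_xF=P_x$ on $S$ and $\|F\|_{C^m}\le CM$. If instead $|P_x-P_{x'}|_{x,|x-x'|}\le M$ for $x\neq x'$, there is such an $F$ with $\|F\|_{C^{m,\omega}}\le CM$.
\end{lemma}

Whitney's construction is linear, so the $\Hil$-valued statement follows by testing against unit vectors.

For a subspace $V\subset\Hil$, a jet is \underline{$V$-valued} if it vanishes on $V^\perp$. The next lemma glues solutions by storing their variance in new coordinates.

\begin{lemma}[Gluing]\label{lem:glue}
Let $\delta^*:\Rn\to[0,\infty)$ be $1$-Lipschitz, and put $\Omega=\{\delta^*>0\}$. Let $\dim V\le D$ and $A\ge10$. For each $x\in\Omega$, let $R_x$ be a $V$-valued jet, and let $F_x$ be a map on $B_x=B(x,\delta^*(x)/A)$ of width at most $A$ which is a solution on $E\cap B_x$. Assume that for all $x,x'\in\Omega$,
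\[
[F_x]_{B_x}\le A,\qquad|J_xF_x-R_x|_{x,\delta^*(x)}\le A,\qquad|R_x-R_{x'}|_{x,\delta^*(x)+|x-x'|}\le A.
\]
Then there is a map $F$ on $\Omega$ of width at most $A'$ which is a solution on $E\cap\Omega$, with $[F]_\Omega\le A'$ and $|J_xF-R_x|_{x,\delta^*(x)}\le A'$ for $x\in\Omega$. Here $A'$ depends only on $A,m,n,d$.
\end{lemma}

\begin{proof}
Choose points $x_\nu$ such that the balls $\frac14B_{x_\nu}$ cover $\Omega$ and the balls $B_{x_\nu}$ split into a bounded number of classes of disjoint balls. Choose smooth $\theta_\nu$ supported in $\frac12B_{x_\nu}$, with $\sum\theta_\nu^2=1$ on $\Omega$ and $|\da\theta_\nu|\le A'\delta^*(x_\nu)^{-|\alpha|}$ for $|\alpha|\le m+1$.

Apply to each $F_\nu=F_{x_\nu}$ an orthogonal map fixing $V$ pointwise, so that all of them take values in one space of dimension at most $D+A$. This preserves the hypotheses. Put
\[
\bar F=\sum_\nu\theta_\nu^2F_\nu,\qquad F=\bar F\oplus\bigoplus_{\text{classes }\mathcal C}\ \sum_{\nu\in\mathcal C}\theta_\nu(F_\nu-\bar F).
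\]
Then $FF^*=\sum\theta_\nu^2F_\nu F_\nu^*$, so $F$ is a solution.

Fix $x$, put $\delta=\delta^*(x)$, and let $c$ be a small constant depending on $A$. On $B(x,c\delta)$, each relevant $F_\nu-R_x$ has bounded seminorm and derivatives of order $\alpha$ bounded by $A'\omega(\delta)\delta^{m-|\alpha|}$. By the product rule and the inequality $t/\delta\le\omega(t)/\omega(\delta)$ for $t\le\delta$, the same holds for $F-R_x$. If $|x-x'|\ge c\delta$, we bound $\nabla^mF(x)-\nabla^mF(x')$ by passing through $\nabla^mR_x$ and $\nabla^mR_{x'}$.
\end{proof}

\begin{lemma}[Factorization]\label{lem:fact}
Let $\dim V\le D$, let $P$ be a $V$-valued jet, and let $Y:\Pol\to V$ satisfy $YP=I$ on $V$. Put $\Pi=PY$. Suppose that $g=\gamma(P)+\Gamma$ is positive semidefinite and $\|Y\|^2\|\Gamma\|\le\frac12$. Then $g=\gamma(\tilde P)+G$, where $\tilde P$ is $V$-valued, $G\succeq0$, $\ran G\subset\ker Y$, and
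\begin{gather}
|\tilde P-P|\le C(1+\|\Pi\|)\|\Gamma\|\|Y\|,\label{eq:fact1}\\
(I-\Pi)\Gamma(I-\Pi)^*=G+\gamma\big((I-\Pi)(\tilde P-P)\big).\label{eq:fact2}
\end{gather}
The jet $\tilde P$ depends continuously on $(P,Y,\Gamma)$.
\end{lemma}

\begin{proof}
Put $Z=Y\Gamma Y^*$, so that $YgY^*=I+Z$. Put
\[
\tilde P=gY^*(I+Z)^{-1/2}=(P+\Gamma Y^*)(I+Z)^{-1/2}.
\]
Then $G=g-\gamma(\tilde P)$ is a Schur complement of $g$, so $G\succeq0$ and $YG=0$. We have $(I+Z)^{-1/2}=I+Z\phi(Z)$ with $\phi$ bounded on $[-\frac12,\frac12]$, and $PZ=\Pi\Gamma Y^*$. This gives \eqref{eq:fact1}. To get \eqref{eq:fact2}, multiply both expressions for $g$ by $I-\Pi$ on the left and by $(I-\Pi)^*$ on the right.
\end{proof}

\section{Finiteness principle for quadratic selection}\label{sec:fin}

\begin{theorem}\label{thm:FP}
Let $E\subset\Rn$ be arbitrary, and let $\omega$ be a modulus. Suppose that each $S\subset E$ with $\#S\le\ksh$ has a solution $F^S$ with $\|F^S\|_{C^{m,\omega}}\le M$.
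\begin{enumerate}
\item There is a solution on $E$ of width at most $C$ with $\|F\|_{C^{m,\omega}}\le CM$.
\item If all the $F^S$ have the same jet $P_0$ at a point $x_0\in E$, there is a solution on $E$ of width at most $C$ with $J_{x_0}F=P_0$.
\end{enumerate}
\end{theorem}

As in \cite{F05,FIL}, we pass to smaller scales until the set of possible jets gains a new direction. The use of translation invariant complements comes from \cite{CFIK}. Here there are two kinds of directions to follow, and the dependence of a jet on its Gram matrix has to be linearized.

\subsection{The local problem}
By \underline{data} we mean a triple $(\omega,E,K)$ with $E$ finite. The map $\tau_{y,\delta}$ preserves seminorms and takes solutions to solutions for the \underline{rescaled data}
\[
\big(\omega(\delta\,\cdot)/\omega(\delta),\ (E-y)/\delta,\ K(y+\delta\,\cdot)/(\delta^m\omega(\delta))^2\big).
\]
Properties of a rescaled jet always refer to the rescaled data. Put $B=B(0,1)$.

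\begin{definition}
A jet $P$ is \underline{$(k,M)$-admissible} if each $S\subset E\cap B$ with $\#S\le k$ has a solution $F$, defined on $B$, with $[F]_B\le M$ and $|J_0F-P|\le M$. It is \underline{$(k,M)$-exact at $y\in B$} if the same holds with $J_yF=P$ in place of the last inequality.

The \underline{cost} $c(P)\le\infty$ is the least positive integer $t$ for which there is a map $F$ on $B(0,1/t)$ of width at most $t$ which is a solution on $E\cap B(0,1/t)$ and satisfies $[F]_{B(0,1/t)}\le t$ and $|J_0F-P|\le t$.
\end{definition}

These notions depend only on $\gamma(P)$. By mixing, the Gram matrices of the $(k,M)$-admissible jets form a convex set, and so do those of the jets that are $(k,M)$-exact at $y$. If $Q$ is $(k,M)$-exact at $y$, then $Q$ is $(k,CM)$-admissible, and $\tau_{y,\delta}Q$ is $(k,M)$-admissible whenever $B(y,\delta)\subset B$. Also, for $\delta\le1$,
\begin{equation}\label{eq:cost}
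c(P)\le c(P')+|P-P'|+1,\qquad c(P)\le\delta^{-1}c(\tau_{0,\delta}P)+1.
\end{equation}

\begin{proposition}\label{prop:local}
There are $k$ and $A$, depending only on $m,n,d$, such that for all data every $(k,1)$-admissible jet has cost at most $A$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:FP} via Proposition \ref{prop:local}]
We may take $M=1$. We apply Lemma \ref{lem:k} below to $H_0$; in case (2) we first replace $H_0(x_0)$ by $\{\gamma(P_0)\}$ and adjoin $x_0$ to $S$. It shows that the hypothesis holds for $\#S\le k$, with $C$ in place of $1$.

Suppose first that $E$ is finite. In case (1) put $\delta^*\equiv1$, $R_x=0$ and $V=0$. In case (2) put $\delta^*(x)=|x-x_0|$, $R_x=P_0$ and $V=(\ker P_0)^\perp$. Then $\tau_{x,\delta^*(x)}R_x$ is $(k,C)$-admissible whenever $\delta^*(x)>0$. After dividing by $C$, Proposition \ref{prop:local} supplies the maps $F_x$ needed in Lemma \ref{lem:glue}, and that lemma gives $F$. In case (2), its estimates show that $F$ extends to $x_0$ with jet $P_0$ and that $[F]_{\Rn}\le C$.

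For general $E$, rotate the solutions on the finite subsets of $E$ into one finite-dimensional space, fixing $V$. The sets $K(x)$ are closed, so the Arzel\`a--Ascoli theorem gives a solution on $E$.
\end{proof}

\begin{lemma}[Transport]\label{lem:transport}
Let $Q$ be a jet, $y\in B$ and $\delta>0$. Suppose that each $S\subset E\cap B$ with $\#S\le(D(2D+1)+1)k$ has a solution $F$ with $[F]_B\le M$ and $|J_yF-Q|_{y,\delta}\le A$. Then some jet $Q'$ with $|Q'-Q|_{y,\delta}\le A$ is $(k,M)$-exact at $y$.
\end{lemma}

\begin{proof}
Given $S$, consider all pairs $(Q^\circ,J_yF)$ such that $\gamma(Q^\circ)=\gamma(Q)$ and $F$ is a solution on $S$ with $[F]_B\le M$ and $|J_yF-Q^\circ|_{y,\delta}\le A$. View each pair as an operator $\Hil\to\Pol\oplus\Pol$. By mixing, the Gram matrices of these operators form a convex set, in a space of dimension $D(2D+1)$.

By Helly's theorem, the finitely many sets with $\#S\le k$ have a common point. Realize it by a pair $(Q,Q')$. For each $S$, an orthogonal map carries the corresponding pair $(Q^\circ,J_yF)$ to $(Q,Q')$.
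\end{proof}

\subsection{States}
Suppose from now on that Proposition \ref{prop:local} is false. To avoid a hierarchy of constants we work in an ultrapower, with the usual transfer principle \cite{Gol}. Data and jets are now internal. We write $a\lesssim b$ or $a=O(b)$ if $a/b$ is limited, that is, bounded by a standard number. We write $a=o(b)$ if $a/b$ is infinitesimal.

The standard parts of the limited elements of an internal subspace $X$ of $\Pol$ form a subspace $\st X$ of the same dimension. The same applies in any standard finite-dimensional space. The direction of a vector $R\ne0$ is $\dir R=\st(R/|R|)$.

We call a jet \underline{admissible}, or \underline{exact at $y$}, if it has that property for some unlimited $k$ and limited $M$. Limited perturbations preserve admissibility. A jet is \underline{bad} if it is admissible and has unlimited cost. A sequence of counterexamples to Proposition \ref{prop:local} defines a bad jet.

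For a standard space $X$ of polynomials of degree at most $m$, let $X_{[j]}$ be its image under truncation to degree $j$. Put
\[
h(X)=(\dim X_{[0]},\dots,\dim X_{[m]}).
\]
We order these vectors lexicographically. Note that $X\subsetneq X'$ implies $h(X)<h(X')$. Let $\ini X$ be the graded space spanned by the lowest order homogeneous parts of the elements of $X$. Then $h(\ini X)=h(X)$.

For a jet $Q$, let $U(Q)\subset\Pol$ be the standard part of the span of the eigenvectors of $\gamma(Q)$ with unlimited eigenvalues. Equivalently, $U(Q)$ consists of the vectors $\st(Qe)$ with $e$ infinitesimal and $Qe$ limited. In particular, $U(Q\oplus Q')\supset U(Q)+U(Q')$.

Let $h_0$ be the largest value of $h(U(Q))$ over all bad jets for all data, and let $r$ be its last entry. Fix a standard subspace $V\subset\Hil$ of dimension $r$, and let $\Pol_V$ be the space of $V$-valued jets. We split a jet as $Q=Q_V+Q_\perp$, according to $\Hil=V\oplus V^\perp$. In a direct sum $P\oplus R$ with $P\in\Pol_V$, the summand $R$ is placed on $V^\perp$. For $P\in\Pol_V$, let $\sigma(P)$ be its least singular value on $V$, with $\sigma=\infty$ if $r=0$.

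A \underline{state} is a bad $V$-valued jet $P$, together with its data, such that $\sigma(P)$ is unlimited and $U(P)=\st\ran P$ has $h(U(P))=h_0$. States exist: take a bad jet attaining $h_0$, discard its limited singular values, and rotate.

\begin{lemma}\label{lem:max}
Let $P\in\Pol_V$ have unlimited $\sigma(P)$, and suppose that $h(\st\ran P)=h_0$.
\begin{enumerate}
\item Suppose that $P\oplus G^{1/2}$ is bad, and that $\st\ran G$ meets $\st\ran P$ only in $0$. Then $G$ is limited and $P$ is a state.
\item Suppose that $Q$ is bad, $Q_V=P$, and $|Q_\perp|^2\lesssim\sigma(P)$. Then $P$ is a state.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $G$ were unlimited, $U(P\oplus G^{1/2})$ would strictly contain $\st\ran P$. This contradicts the choice of $h_0$.

(2) Apply Lemma \ref{lem:fact} with $\Gamma=\gamma(Q_\perp)$ and with $Y$ the left inverse of $P$ that vanishes on $(\ran P)^\perp$. Then $\tilde P-P$ is limited, and (1) applies to $\tilde P\oplus G^{1/2}$.
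\end{proof}

Given a state $P$, call a number $\lambda$ \underline{small} if $|\lambda|^j\le\min\{\sigma(P),c(P)\}$ for every standard $j$. There are unlimited small numbers, and sums and products of small numbers are small. A jet $Q$ is \underline{near} $P$ if $|Q-P|$ is small. By \eqref{eq:cost}, admissible jets near $P$ are bad. Lemma \ref{lem:max}(2) now gives
\begin{equation}\label{eq:flat}
\text{if $Q$ is admissible and near $P$, then $Q_V$ is a state with $U(Q_V)=U(P)$.}
\end{equation}
It follows that the admissible $V$-valued jets near $P$ form a convex set. Indeed, $(1-t)\gamma(P^0)+t\gamma(P^1)$ is the Gram matrix of
\[
\big((1-t)P^0+tP^1\big)\oplus\sqrt{t(1-t)}\,(P^1-P^0).
\]

Let $T(P)$ be the set of standard $R\in\Pol_V$ such that $P+sR$ is admissible for some unlimited small $s>0$. By convexity the same then holds for all smaller $s\geq0$, and $T(P)$ is a convex cone. Moreover,
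\begin{equation}\label{eq:dir}
\dir(P'-P)\in T(P)
\end{equation}
whenever $P'\in\Pol_V$ is admissible and near $P$, and $|P'-P|$ is unlimited. To see this, follow the segment from $P$ to $P'$ for an unlimited distance, short enough that the segment stays within $1$ of the ray in direction $\dir(P'-P)$.

Let $W(P)$ be the span of $T(P)$, and let $h_1$ be the largest value of $h(W(P))$ over all states.

\begin{lemma}\label{lem:normal}
There is a state $P$ for which $W=W(P)$ and $U=U(P)$ satisfy the following.
\begin{enumerate}
\item $h(W)=h_1$ and $T(P)=W$.
\item $U$ and $W$ are graded.
\item $U^\perp\subset\Pol$ and $W^\perp\subset\Pol_V$ are invariant under translations of the variable.
\end{enumerate}
\end{lemma}

\begin{proof}
\textbf{Centering.} Take a state with $h(W(P))=h_1$, and a basis $R_a$ of $W(P)$ inside $T(P)$. For a sufficiently small unlimited $\Lambda$, convexity shows that $P'=P+\Lambda\sum R_a$ is a state with $\pm R_a\in T(P')$ for all $a$. By maximality, $T(P')=W(P')=W(P)$. Also $U(P')=U(P)$. So we may assume (1).

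\textbf{Grading.} Choose a basis $w_1,\dots,w_p$ of $W$ whose lowest order parts form a basis of $\ini W$. Put $w_0=0$. By Lemma \ref{lem:transport} there is $Q^0=P+O(1)$ exact at $0$. Let $\eta$ be the infinitesimal distance between $\ran Q^0_V$ and $U$.

Choose an infinitesimal $\delta$ such that $\Lambda=\delta^{-m-1}$ is small, $\eta\Lambda\le1$, and all $P+\Lambda w_a$ are admissible. Choose $Q^a=P+\Lambda w_a+O(1)$ exact at $0$, for $a\geq1$.

The map $\tau=\tau_{0,\delta}$ multiplies the part of degree $j$ by $\delta^{j-m}/\omega(\delta)$, which lies in $[1,\Lambda]$. Hence $\sigma(\tau Q^a_V)\gtrsim\sigma(P)$, and $c(\tau Q^a)\gtrsim\delta c(P)$ by \eqref{eq:cost}. The quantities $|\tau Q^a_\perp|$ and $|\tau(Q^a-Q^0)|$ are small. Since $\eta=o(\delta^m)$, we have $\st\ran\tau Q^a_V=\ini U$.

By Lemma \ref{lem:max}(2), the $\tau Q_V^a$ are states, and they are near one another. Since $\Lambda\delta^m$ is unlimited, $\dir\tau(Q^a_V-Q^0_V)$ is a positive multiple of the lowest order part of $w_a$ for $a\ge1$. By \eqref{eq:dir} and maximality, $W(\tau Q^0_V)=\ini W$. Centering again, we obtain (1) and (2).

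\textbf{Multiplication.} Let $R$ be a standard homogeneous jet of degree less than $m$, and let $t$ be unlimited and small. We claim that
\begin{equation}\label{eq:mult}
\text{if $P\pm t^2R$ are admissible, then so is }(P+tx_iR)\oplus t^2R.
\end{equation}
Given $S$, take solutions $F^\pm$ for the two jets. Put $\bar F=(F^++F^-)/2$, $\Delta=(F^+-F^-)/2$ and $q=x_i/t$, and define
\[
F=(\bar F+q\Delta)\oplus\sqrt{1-q^2}\,\Delta.
\]
Then $FF^*=\frac{1+q}2F^+(F^+)^*+\frac{1-q}2F^-(F^-)^*$, so $F$ is a solution on $S$. In the $C^{m,\omega}$ norm on $B$ we have $\bar F=P+O(1)$ and $\Delta=t^2R+O(1)$. Hence $F=(P+tx_iR)\oplus t^2R+O(1)$, which proves \eqref{eq:mult}.

If $R\in W$, then \eqref{eq:mult} and \eqref{eq:flat} give $x_iR\in W$.

Next let $u\in U$ be homogeneous of degree less than $m$. Choose $e\in V$ with $|e|\lesssim1/\sigma(P)$ and $\st(Pe)=u$, and choose a standard unit vector $e'\in V^\perp$. For small $s$,
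\[
\gamma(P+s\,Pe\otimes e')=\gamma\big(P(I+s^2ee^*)^{1/2}\big),\qquad P(I+s^2ee^*)^{1/2}=P+O(1).
\]
So $P\pm t^2u\otimes e'$ are admissible for a sufficiently small unlimited $t$. Now \eqref{eq:mult} gives a bad jet $Q$ with $U(Q)\supset U+\R x_iu$. By the choice of $h_0$, $x_iu\in U$.

For our inner product, multiplication by $x_i$ is adjoint to $\partial_i$. Thus $U^\perp$ and $W^\perp$ are closed under differentiation, and (3) follows.
\end{proof}

We fix this state $P$ for the rest of the section. Note that every $\tau_{y,\delta}$ preserves $U^\perp$ and $W^\perp$.

\begin{lemma}[Descent]\label{lem:descent}
Let $X$ be $U$ or $W$, and let $X_1$ be an internal subspace with $\st X_1=X$. Let $\Pi$ be the projection onto $X_1$ along $X^\perp$. Let $y\in B$ and $\delta_1\le1$, and let $X'$ be a standard subspace containing $\st(\tau_{y,\delta_1}X_1)$. Then $h(X')\ge h(X)$.

If equality holds, then $X'\cap X^\perp=0$, and $\Pi$ has limited norm with respect to $|\cdot|_{y,\delta}$ for all $\delta\in[\delta_1,1]$.
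\end{lemma}

\begin{proof}
We use only that $\Pi$ is limited. This is preserved by translation, so we may take $y=0$.

Let $u\in X$ be standard and homogeneous of degree $j$, and put $R=\delta_1^{-j}(\Pi u)(\delta_1\,\cdot)$. Then $R-u\in X^\perp$, and the terms of $R$ of degree at least $j$ are limited. There are two cases.
\begin{itemize}
\item[(a)] $R$ is limited. Then $u$ is the orthogonal projection to $X$ of $\st R\in X'$.
\item[(b)] $R$ is unlimited. Then $\dir R$ is a nonzero element of $X'\cap X^\perp$ of degree less than $j$.
\end{itemize}
Let $j_0\le\infty$ be the least index with $(X'\cap X^\perp)_{[j_0]}\ne0$. Case (a) holds for all $j\le j_0$. So for $j\le\min\{j_0,m\}$, orthogonal projection maps $X'_{[j]}$ onto $X_{[j]}$, and it has a nonzero kernel if $j=j_0$. Therefore $h(X')\ge h(X)$, with strict inequality if $j_0<\infty$.

If equality holds, then (a) always holds, so $\Pi$ is limited at scale $\delta_1$. At scale $\delta$, the block of $\Pi$ from degree $j$ to degree $i$ is multiplied by $\delta^{i-j}$. It is therefore limited at all scales between $\delta_1$ and $1$.
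\end{proof}

\subsection{A coherent choice of jets}
Put $E'=E\cap B(0,\frac12)$.

\begin{lemma}\label{lem:guide}
There are an unlimited $k$, a limited $M$, and an internal family of jets $Q_y=P_y\oplus G_y^{1/2}$, $y\in E'$, such that $Q_y$ is $(k,M)$-exact at $y$ and
\[
Q_y=P+O(1),\qquad P_y-P\in W^\perp,\qquad\ran G_y\subset U^\perp.
\]
Let $\LL_y$ be the convex set of pairs $(\xi,G)$, with $\xi\in\Pol_V$, $G\succeq0$ and $\ran G\subset U^\perp$, for which
\begin{equation}\label{eq:lin}
\gamma(P_y)+P_y\xi^*+\xi P_y^*+G
\end{equation}
is the Gram matrix of a jet exact at $y$. Then there are an unlimited $\Lambda$ and an internal subspace $W_y$ with $\st W_y=W$, such that each $\xi\in W_y$ with $|\xi|\le\Lambda/2$ is the first entry of a pair in $\LL_y$.
\end{lemma}

\begin{proof}
Take a standard simplex in $W$, with vertices $w_a$, whose interior contains the closed unit ball. Take an unlimited small $\Lambda$ such that all $P+\Lambda w_a$ are admissible. Lemma \ref{lem:transport} gives jets $Q^a=P+\Lambda w_a+O(1)$ exact at $y$, with constants independent of $y$.

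For $v$ in the unit ball of $W$, with barycentric coordinates $t_a$, put
\[
g(v)=\sum t_a\gamma(Q^a)=\gamma(\bar P)+\sum t_a\gamma(Q^a-\bar P),\qquad\bar P=\sum t_aQ^a_V.
\]
Apply Lemma \ref{lem:fact} to $\bar P$ and its left inverse with kernel $U^\perp$. This gives $g(v)=\gamma(\tilde P(v))+G(v)$, where $\tilde P(v)=P+\Lambda v+O(1)$ is continuous in $v$ and $\|G(v)\|\lesssim\Lambda^2$.

Let $\rho$ be the orthogonal projection onto $W$. The map $v\mapsto v-\Lambda^{-1}\rho(\tilde P(v)-P)$ has values of size $O(1/\Lambda)$. By Brouwer's theorem it has a fixed point $v=O(1/\Lambda)$. Put $P_y=\tilde P(v)$ and $G_y=G(v)$. Then $P_y-P$ is limited and lies in $W^\perp$. The jet $Q_y$ is exact at $y$ and near $P$, so $G_y$ is limited by Lemma \ref{lem:max}(1).

Let $Y$ be the left inverse of $P_y$ with kernel $U^\perp$, and put $\Pi=P_yY$. Thus $\|Y\|\lesssim1/\sigma(P)$ and $\|\Pi\|\lesssim1$. For a jet $Q$, put $\Delta=Q-P_y$ and
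\begin{equation}\label{eq:xi}
\xi(Q)=\Delta_V+(I-\tfrac12\Pi)\Delta(Y\Delta)^*,\qquad G(Q)=\gamma\big((I-\Pi)\Delta\big).
\end{equation}
Expanding and using $Y^*P_y^*=\Pi^*$, we see that \eqref{eq:lin} equals $\gamma(Q)$ for this pair. So the pair belongs to $\LL_y$ if $Q$ is exact at $y$.

We have $\xi(Q^a)=\Lambda w_a+O(1)$. At the fixed point $v$, put $\bar\xi=\sum t_a\xi(Q^a)$, which is limited. Then
\[
\gamma(P_y)+G_y=g(v)=\gamma(P_y)+P_y\bar\xi^*+\bar\xi P_y^*+\sum t_aG(Q^a).
\]
Multiplying by $I-\Pi$ and $(I-\Pi)^*$ gives $G_y=\sum t_aG(Q^a)$. Hence $P_y\bar\xi^*+\bar\xi P_y^*=0$, and so $(\xi(Q^a)-\bar\xi,G(Q^a))\in\LL_y$.

The vectors $\xi(Q^a)-\bar\xi=\Lambda w_a+O(1)$ satisfy a linear relation with coefficients $t_a$. Their span $W_y$ therefore has standard part $W$, and their convex hull contains the ball of radius $\Lambda/2$ in $W_y$.
\end{proof}

The next lemma is the main step. If the problem at $y$ is still bad at some scale, then the chosen jets agree at that scale and at all larger ones.

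\begin{lemma}\label{lem:thin}
Let $y\in E'$ and $\delta_1\le\frac12$, and suppose that $\tau_{y,\delta_1}Q_y$ has unlimited cost. Then $|Q_{y'}-P_y|_{y,\delta}$ is limited whenever $y'\in E'$ and $\delta\ge\max\{\delta_1,|y-y'|\}$.
\end{lemma}

\begin{proof}
For $\delta\ge1$ this follows from Lemma \ref{lem:guide}, so let $\delta\le1$. Put $\tau=\tau_{y,\delta_1}$, and let $Y,\Pi$ be as in \eqref{eq:xi}. For $G\succeq0$ write $|G|_{y,\delta}=|G^{1/2}|^2_{y,\delta}$.

\textbf{Step 1: the rescaled state.} The jet $\tau Q_y$ is bad, and $P'=\tau P_y$ has $\sigma(P')\gtrsim\sigma(P)$. Apply Lemma \ref{lem:descent} with $X_1=\ran P_y$ and $X'=U(\tau Q_y)$. Equality holds there, by the choice of $h_0$. So $X'=\st\ran P'$ meets $U^\perp$ only in $0$, and $\Pi$ is limited at all scales in $[\delta_1,1]$. By Lemma \ref{lem:max}(1), $P'$ is a state and $|G_y|_{y,\delta_1}$ is limited.

\textbf{Step 2: linearization.} Let $(\xi,G)\in\LL_y$. We claim the following.
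\begin{itemize}
\item If $\tau\xi$ is unlimited, then $\dir\tau\xi\in T(P')$.
\item If $\tau\xi$ is limited, then $|G|_{y,\delta_1}$ is limited.
\end{itemize}
In this step we work in the rescaled coordinates and omit $\tau$. Choose an unlimited $\lambda$ that is small for $P'$, with $\lambda\le|\xi|$ in the first case. Let $t\le1$ be the largest number with $t|\xi|\le\lambda$ and $t|G|\le\lambda^3$.

Put $G_t=tG+(1-t)G_y$. Since $(0,G_y)\in\LL_y$, we have $(t\xi,G_t)\in\LL_y$. So
\[
g=\gamma(P'+t\xi)+\Gamma,\qquad\Gamma=G_t-\gamma(t\xi),
\]
is the Gram matrix of an admissible jet, and $\|\Gamma\|\lesssim\lambda^3$.

By Step 1, the left inverse of $P'+t\xi$ with kernel $U^\perp$ has norm $O(1/\sigma(P'))$, and the associated projection is limited. Lemma \ref{lem:fact} gives $g=\gamma(\tilde P)+\tilde G$, with $\tilde P=P'+t\xi+o(1)$ and $\|\tilde G\|\lesssim\lambda^3$. Thus $\tilde P\oplus\tilde G^{1/2}$ is near $P'$, and hence bad. By Lemma \ref{lem:max}(1), $\tilde G$ is limited and $\tilde P$ is admissible.

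Since $\ran G_t\subset U^\perp$, the identity \eqref{eq:fact2} now gives $|G_t|\lesssim1+|t\xi|^2$. In particular $t|G|<\lambda^3$, so either $t=1$ or $t|\xi|=\lambda$. If $\xi$ is limited, then $t=1$ and $G$ is limited. If $\xi$ is unlimited, then $t|\xi|=\lambda$, and \eqref{eq:dir} applies to $\tilde P$. This proves the claim.

\textbf{Step 3: no new directions.} If $\xi\in W_y$ and $|\xi|=\Lambda/2$, then $\tau\xi$ is unlimited. So Step 2 and Lemma \ref{lem:guide} give $\st(\tau W_y)\subset W(P')$.

Let $\Xi$ be the projection onto $W_y$ along $W^\perp$. By Lemma \ref{lem:descent} and the choice of $h_1$, we have $W(P')\cap W^\perp=0$, and $\Xi$ is limited at all scales in $[\delta_1,1]$. By Step 2, a pair in $\LL_y$ whose first entry lies in $W^\perp$ is therefore limited at scale $\delta_1$, and hence at scale $\delta$.

Now let $(\xi,G)\in\LL_y$ with $|\xi|$ limited. Some pair $(-\Xi\xi,G')$ lies in $\LL_y$. Averaging the two pairs and using $G'\succeq0$, we obtain
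\begin{equation}\label{eq:thin}
|(I-\Xi)\xi|_{y,\delta}\lesssim1,\qquad|G|_{y,\delta}\lesssim1.
\end{equation}

\textbf{Step 4: comparison.} By Taylor's theorem and Lemma \ref{lem:transport}, there is a jet $Q$ exact at $y$ with $|Q-Q_{y'}|_{y,\delta}\lesssim1$. Put $\Delta=Q-P_y$ and $R=P_{y'}-P_y\in W^\perp$. At scale $1$ the jet $\Delta$ is limited. So $Y\Delta$ is infinitesimal, and \eqref{eq:thin} applies to the pair \eqref{eq:xi}.

All remaining estimates are in the norm $|\cdot|_{y,\delta}$. The second bound in \eqref{eq:thin} says that $(I-\Pi)\Delta=O(1)$. Since $\Pi G_{y'}^{1/2}=0$, we also have $\Pi\Delta_\perp=O(1)$. Hence $\Delta_\perp=O(1)$, and so $\Delta=R+O(1)$. By \eqref{eq:xi},
\[
\xi(Q)=R+O(1)+o(|R|_{y,\delta}).
\]
Apply $I-\Xi$, which is limited and fixes $R$. The first bound in \eqref{eq:thin} gives $|R|_{y,\delta}\le O(1)+o(|R|_{y,\delta})$. So $R$ is limited, and therefore so are $\Delta$ and $Q_{y'}-P_y$.
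\end{proof}

\subsection{Proof of Proposition \ref{prop:local}}
If $E'$ is empty, then $F=P$ shows that $c(P)$ is limited, which is a contradiction. So let $E'\neq\emptyset$.

Consider the following internal property of an integer $A$: whenever $c(\tau_{y,\delta_1}Q_y)>A$, the quantities in Lemma \ref{lem:thin} are at most $A$. It holds for every unlimited $A$, and hence for some standard $A\ge D+2$.

Let $\delta(y)$ be the infimum of the $\delta_1\le\frac12$ with $c(\tau_{y,\delta_1}Q_y)>A$, and put $\delta(y)=\frac12$ if there are none. Then $\delta(y)>0$, because $Q_y$ itself is a solution on any ball that meets $E$ only in $y$. By the choice of $A$, or by Lemma \ref{lem:guide} if $\delta(y)=\frac12$,
\begin{equation}\label{eq:compat}
|Q_{y'}-P_y|_{y,\delta(y)+|y-y'|}\lesssim1\quad\text{for all }y,y'\in E'.
\end{equation}

Put $\delta^*(x)=\min_{y\in E'}(\delta(y)+|x-y|)$. Let $z(x)$ be a minimizer, and put $R_x=P_{z(x)}$. The function $\delta^*$ is positive and $1$-Lipschitz. Since
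\[
\delta(z(x))+|z(x)-z(x')|\le2(\delta^*(x)+|x-x'|),
\]
\eqref{eq:compat} gives $|R_x-R_{x'}|_{x,\delta^*(x)+|x-x'|}\lesssim1$.

Let $B_x=B(x,\delta^*(x)/8A)$. If $B_x$ misses $E'$, put $F_x=R_x$. Otherwise pick $y\in B_x\cap E'$ and put $\delta_1=\delta^*(x)/2$. Then $\delta_1<\delta^*(y)\le\delta(y)$, so $c(\tau_{y,\delta_1}Q_y)\le A$. This provides a solution $F_x$ on $B(y,\delta_1/A)\supset B_x$, whose width and seminorm are at most $A$, with $|J_yF_x-Q_y|_{y,\delta_1}\le A$. By \eqref{eq:compat}, $|J_xF_x-R_x|_{x,\delta^*(x)}\lesssim1$.

An internal set of limited numbers has a standard upper bound, so these estimates are uniform in $x$ and $x'$. Lemma \ref{lem:glue}, applied to $E'$, gives a solution $F$ on $E'$ of limited width and seminorm. As $\delta^*(0)\le1$, it satisfies $J_0F=R_0+O(1)=P+O(1)$. Thus $c(P)$ is limited. This contradiction proves the proposition.\qed

\section{A uniform modulus of continuity}\label{sec:mod}

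In this section $E$ is compact, and $H$ is a stable bundle with nonempty fibers $H(x)\subset H_0(x)$. In \cite{F06,JLO}, a modulus of continuity is constructed on one stratum of $E$ at a time. We instead work on the space of configurations, using the method of Michael's selection theorems \cite{Mi}.

For $s=(x_1,\dots,x_{\ksh})\in E^{\ksh}$, let $\Phi(s)$ be the set of compactly supported $C^m$ maps $F$ with $\gamma(J_{x_i}F)\in H(x_i)$ for all $i$. In the \underline{pinned case} we fix $x_0\in E$ and a jet $P_0$ with $\gamma(P_0)\in H(x_0)$, and we also require $J_{x_0}F=P_0$. In both cases $\Phi(s)$ is nonempty. Distances below are taken in the norm $\|\cdot\|_{C^m}$.

\begin{lemma}\label{lem:lsc}
If $F\in\Phi(s)$, then $\dist(F,\Phi(s'))\to0$ as $s'\to s$.
\end{lemma}

\begin{proof}
Let $Z$ be the set of entries of $s$, together with $x_0$ in the pinned case. Given $\eps>0$, choose $\delta<1$ with three properties:
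\begin{itemize}
\item distinct points of $Z$ are more than $4\delta$ apart;
\item $\delta$ serves in Definition \ref{def:GR} for $\gamma(J_zF)$, for each $z\in Z$;
\item the jets of $F$ satisfy \eqref{eq:GR} on each $B(z,\delta)$.
\end{itemize}
Let each entry of $s'$ be within $\delta$ of the corresponding entry of $s$. For $z\in Z$, stability gives jets $P_x$ at $z$ and at the entries of $s'$ in $B(z,\delta)$. After an orthogonal map we may assume that $P_z=J_zF$.

The differences $R_x=P_x-J_xF$ satisfy \eqref{eq:GR} with $2\eps$ inside each ball, and $R_z=0$. Hence $|\da R_x(x)|\le2\eps\delta^{m-|\alpha|}$. So \eqref{eq:GR} holds with $C\eps$ between different balls as well. Lemma \ref{lem:W} gives a map of norm at most $C\eps$ with the jets $R_x$. Its sum with $F$ lies in $\Phi(s')$.
\end{proof}

\begin{lemma}\label{lem:mod}
The number $M_0=\sup_s\dist(0,\Phi(s))$ is finite. For each $M>M_0$ there is a modulus $\omega$ such that every $S\subset E$ with $\#S\le\ksh$ has a solution $F^S$ with $\|F^S\|_{C^{m,\omega}}\le6M$. In the pinned case, $J_{x_0}F^S=P_0$.
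\end{lemma}

\begin{proof}
By Lemma \ref{lem:lsc}, $\dist(0,\Phi(s))$ is locally bounded, so $M_0<\infty$.

We build a finitely branching tree. A node of generation $j$ is a pair $(X,F)$, where $X\subset E^{\ksh}$ is compact and $\dist(F,\Phi(s))<2^{-j}M$ for all $s\in X$. The root is $(E^{\ksh},0)$.

Given a node $(X,F)$ and $s\in X$, choose $F_s\in\Phi(s)$ within $2^{-j}M$ of $F$. By Lemma \ref{lem:lsc}, $s$ has a compact neighborhood $X_s$ in $X$ on which $\dist(F_s,\Phi(\cdot))<2^{-j-1}M$. Finitely many $X_s$ cover $X$. The corresponding pairs $(X_s,F_s)$ are the children of $(X,F)$.

Each $s$ lies in all the sets of some infinite branch. The maps along this branch converge to a map $F^s$ with $\|F^s\|_{C^m}\le2M$. Since the $K(x)$ are closed, $F^s$ is a solution on the entries of $s$. In the pinned case its jet at $x_0$ is $P_0$.

Every $F^s$ lies within $2^{1-j}M$ of one of the finitely many maps of generation $j$, and these have compact support. Therefore
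\[
\omega_0(t)=\frac1{6M}\sup_s\sup_{|x-x'|\le t}|\nabla^mF^s(x)-\nabla^mF^s(x')|
\]
is at most $1$ and tends to $0$ as $t\to0$. The concave function
\[
\omega(t)=\min\Big\{1,\ t+\inf_{u>0}\big(\omega_0(u)+t/u\big)\Big\}
\]
is a modulus, and $\omega\ge\omega_0$.
\end{proof}

\section{Main Proof}\label{sec:main}

Part (1) of Theorem \ref{thm:qual} is Lemma \ref{lem:term}. If $F$ is a solution on $E$, then Taylor's theorem and induction on $l$ give $\gamma(J_xF)\in H_l(x)$ for all $x$ and $l$. This proves the necessity in part (2) and one inclusion in part (3). Multiplying $F$ by cutoffs on larger and larger balls, we also get $\|H^*\|\le\|F\|_{C^m}$ when $E$ is compact.

Suppose now that all fibers of $H^*$ are nonempty. If $E$ is compact, apply Lemma \ref{lem:mod} to $H^*$ without pinning, so that $M_0=\|H^*\|$. Theorem \ref{thm:FP}(1) then gives the solution claimed in Theorem \ref{thm:quant}.

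Finally, let $E$ be closed, let $x_0\in E$, and let $\gamma(P_0)\in H^*(x_0)$. Choose smooth functions $\theta_\nu$ with $\sum\theta_\nu^2=1$, whose supports are compact, locally finite, and split into at most $C$ classes of disjoint sets. We may arrange that $\theta_0=1$ near $x_0$.

The restriction of $H^*$ to $E_\nu=E\cap\operatorname{supp}\theta_\nu$ is stable. By Lemma \ref{lem:mod} and Theorem \ref{thm:FP}, there is a solution $F_\nu$ on $E_\nu$ of width at most $C$. For $\nu=0$ we use the pinned case, so that $J_{x_0}F_0=P_0$. Rotate all the $F_\nu$ into one space of dimension at most $C$, and put
\[
F=\bigoplus_{\text{classes }\mathcal C}\ \sum_{\nu\in\mathcal C}\theta_\nu F_\nu.
\]
Then $FF^*=\sum\theta_\nu^2F_\nu F_\nu^*$. So $F$ is a solution on $E$, its width is bounded in terms of $m,n,d$, and $\gamma(J_{x_0}F)=\gamma(P_0)$. This proves parts (2) and (3).\qed

\section{The value of $k^\sharp$}\label{sec:k}

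Proposition \ref{prop:local} gives no value for $k$. The lemma below, which we used in the proof of Theorem \ref{thm:FP}, allows us to test only $2^{L+1}$ points. It adapts to Gram matrices an argument of Shvartsman \cite{Shv}, which is also behind the improved finiteness number in \cite{JLO}. Its proof uses nothing from Sections \ref{sec:fin}--\ref{sec:main}.

\begin{lemma}\label{lem:k}
Let $H$ be a convex bundle over a finite set $S$. Suppose that for each $S'\subset S$ with $\#S'\le\ksh$ there is $F$ with $\|F\|_{C^{m,\omega}}\le1$ and $\gamma(J_xF)\in H(x)$ for $x\in S'$. Then the same holds for $S'=S$, with a bound on the norm depending only on $m,n,d$ and $\#S$.
\end{lemma}

\begin{proof}
We use induction on $q=\#S$, and we may assume that $q>\ksh$. Let $A$ be a bound valid for smaller sets.

Any subset of $S$ with at least two points splits into two nonempty parts whose distance is at least $1/q$ times its diameter. Starting from $S^0=S$, split $S^i$ in this way into a larger part $S^{i+1}$ and a smaller part $S_i$, until we reach a single point $S^J=\{v\}$. Then $J\ge\log_2q>L+1$. If $x\in S_i$ and $x'\in S_j$ with $i<j$, then
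\begin{equation}\label{eq:tree}
|x-v|+|v-x'|\le2\diam S^i\le2q|x-x'|.
\end{equation}

For $0\le i<J$, consider the maps $F$ with $\|F\|_{C^{m,\omega}}\le A$ that satisfy the constraints on $S_i\cup\{v\}$. By mixing, their Gram matrices $\gamma(J_vF)$ form a convex set. Any $L+1$ of these $J$ sets involve only a proper subset of $S$, so they have a common point by the induction hypothesis. By Helly's theorem all of them have a common point.

After orthogonal maps, we obtain maps $F_i$ with the same jet $P_v$ at $v$. Put $P_x=J_xF_i$ for $x\in S_i$. Comparing jets from different parts through $P_v$ and using \eqref{eq:tree}, we get
\[
|P_x-P_{x'}|_{x,|x-x'|}\le Cq^{m+1}A\quad\text{for all distinct }x,x'\in S.
\]
Lemma \ref{lem:W} completes the proof.
\end{proof}

\end{document}
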